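# The optimal rate of distributed function computation is uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two users observe correlated i.i.d. sources over finite alphabets. Each sends one message to a fusion center, which must compute a symbolwise function of the sources. We prove that no algorithm approximates the minimum sum rate, or the minimum information leakage, to within any fixed number of bits. This holds even for strictly positive rational source distributions. The problem therefore has no single-letter or finite-letter solution with computable cardinality bounds. The same method shows that the sum capacity of the three-user discrete memoryless interference channel is uncomputable.

## 1. Introduction

Let $(S_1^n,S_2^n)$ be i.i.d. with law $P$ on a finite product alphabet, and let $F_i=f(S_{1,i},S_{2,i})$. User $l$ sends $M_l=e_l(S_l^n)$, and a decoder estimates $F^n$ from $(M_1,M_2)$. Consider sequences of codes with vanishing block error probability. Let $R^*$ be the infimum of their sum rates, and let $\Delta^*$ be the infimum of their leakage rates
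$$\tfrac1n I(S_1^n,S_2^n;M_1,M_2\mid F^n).$$
This is the two-user case of the fusion-center model of Chou and Kliewer [1]. Logarithms are to base 2.

### Previous results

Chou and Kliewer determine the rate–leakage region for independent sources. For correlated sources they give inner and outer bounds that do not match. The recent extension [10] likewise obtains the exact region under an independence assumption.

The correlated case goes back to Körner and Marton [2] and has remained open even without leakage constraints. It is solved for one encoder with side information at the decoder [5], and for special sources or functions [2, 4, 7, 8]. Other achievability results combine random and algebraic codes [3, 6]. Tsujino and Watanabe [9] recently used multi-letter codes to determine when Slepian–Wolf coding is optimal for the binary sum.

The goal of this line of work is a computable characterization of the optimal rates. Whether such characterizations exist in general is an old question in multi-user information theory; see Körner [11].

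The known undecidability results do not answer it. Li [12], Kühne and Yashfe [13], and Yashfe [14] treat network coding and entropy cones. Their theorems concern exact feasibility or membership, with unboundedly many terminals or variables, and do not exclude approximation. Elkouss and Pérez-García [15] do exclude approximation of capacity, but for channels with memory. To our knowledge, approximation of optimal vanishing-error rates had not been ruled out for any classical finite-alphabet memoryless source or channel coding problem.

### New results

**Theorem 1.** There is an algorithm that, given a Turing machine $\mathcal M$, outputs a strictly positive rational distribution $P$ on a product of two finite alphabets, a function $f$, and rationals $R$ and $\varepsilon_0>0$ such that:

1. If $\mathcal M$ halts, then $R^*\le R-1$.
2. If $\mathcal M$ does not halt, then every code of any length $n$ with average symbol error probability at most $\varepsilon_0$ has $H(M_1,M_2)\ge n(R+1)$. In particular, $R^*\ge R+1$.

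The alphabets can be taken to be subsets of a finite abelian group, with $f(s_1,s_2)=s_1+s_2$.

**Theorem 2.** There is an algorithm that, given $\mathcal M$, outputs a three-user discrete memoryless interference channel with rational transition probabilities, and a rational $C$, such that the sum capacity is at least $C+1$ if $\mathcal M$ halts and at most $C-1$ otherwise.

By a *finite-letter formula* we mean an algorithm that turns an instance into an expression
$$\min\{\psi_0(q):\ \psi_1(q)\le0,\dots,\psi_j(q)\le 0\},$$
where $q$ ranges over a finite-dimensional probability simplex and the $\psi_i$ are computable continuous functions. This covers mutual-information expressions in any computable number of source letters and auxiliary variables, with computable cardinality bounds, Markov conditions, and conditions such as $H(F\mid U_1,U_2)=0$.

**Corollary 3.** Each of $R^*$ and $\Delta^*$ has the following properties.

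1. No algorithm approximates it to within any fixed additive error.
2. No algorithm enumerates, for every instance, lower bounds whose supremum is the true value.
3. It has no finite-letter formula.

The same holds for the two-encoder sum-rate–distortion function with Hamming distortion on $f$. With lower and upper bounds interchanged, it also holds for the sum capacity of three-user interference channels.

*Proof.* The leakage of a code is $H(M_1,M_2)-H(F^n)+H(F^n\mid M_1,M_2)$. By Fano's inequality, the gap in Theorem 1 transfers to $\Delta^*$, shifted by the computable number $H(F_1)$. Grouping symbols into blocks makes the gap arbitrarily large, which proves (1).

An algorithm as in (2) would enumerate the non-halting machines. A finite-letter formula would give such an algorithm, because its value exceeds a rational $t$ exactly when the computable real $\min_q\max(\psi_0-t,\psi_1,\dots,\psi_j)$ is positive. The final assertions follow in the same way from Theorems 1 and 2. ∎

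Adding users with constant inputs extends the result to the fusion-center model of [1] for every $L\ge2$ users, and to its user-centric model for every $L\ge3$. The alphabets in our construction grow with $\mathcal M$, so fixed instances such as the binary sum are not settled here.

### Idea of the proof

The decoder must compute a sum $X+Y$ and also learn a sparse random sample of parity checks of $Y$. The polynomial Freiman–Ruzsa theorem forces a near-optimal encoder of $X$ to be close to a group homomorphism. The sample is cheaper to send when the code makes checks at different time indices coincide. Such coincidences define permutations of the $n$ time indices. We arrange that the saving is maximal only when these permutations pass a *subgroup test*, and the value of such tests is known to be uncomputable.

## 2. Tools and the key proposition

We use two deep results. The first is due to Bowen, Chapman, Lubotzky and Vidick [16, Theorems 7.3 and 7.4], together with the companion paper [17].

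Let $K$ be a finite set of nontrivial elements of a free group. In an action of that group, the *pattern* of a point is the set of words in $K$ that fix it.

**Theorem A.** From $\mathcal M$ one can compute a finite set $K$ of nontrivial words in a finitely generated free group, a family $\mathcal P\subseteq2^K$, and a rational $\lambda\in(0,1]$ such that:

- If $\mathcal M$ halts, some action on a nonempty finite set has all its patterns in $\mathcal P$.
- Otherwise, in every finite action at least a fraction $\lambda$ of the points have patterns outside $\mathcal P$.

In [16], a test is a distribution on finitely many challenges, each of which inspects finitely many words. To obtain the form above, let $K$ consist of all nontrivial inspected words, and let $\mathcal P$ consist of the patterns that pass every challenge of positive probability.

For random variables in an abelian group, the Ruzsa distance is
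$$\mathrm d[X;Y]=H(X'-Y')-\tfrac12H(X)-\tfrac12H(Y),$$
where $X',Y'$ are independent copies of $X,Y$. It is nonnegative, symmetric, and satisfies the triangle inequality. If $U_V$ is uniform on a subgroup $V$ and $\pi$ is the quotient map, then
$$2\,\mathrm d[X;U_V]=H(\pi X)+\big(\log|V|-H(X\mid\pi X)\big). \tag{1}$$
Both terms on the right are nonnegative.

**Theorem B** (Gowers, Green, Manners and Tao [18, Theorem 1.3]). If $X,Y$ take values in a finite abelian group of exponent $q$, there is a subgroup $V$ with $\mathrm d[X;U_V],\ \mathrm d[Y;U_V]\le C_0q^3\,\mathrm d[X;Y]$. Here $C_0$ is an absolute constant.

**Conventions.** Constants in $O(\cdot)$ are computable from $\mathcal M$. They do not depend on the block length $n$, the code, or the parameter $p$ below. "Small $p$" means smaller than a positive bound computable from $\mathcal M$. The *nullity* of an indexed family of vectors is its size minus its rank.

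**Setting.** Let $G=(\mathbb Z/2^k)^m$ and $A\subseteq G$. Let $\ell_1,\dots,\ell_\kappa$ be nonzero linear forms on $\mathbb F_2^m$, with repetitions allowed. We apply them to $G$ by reducing modulo 2, and we put $\ell_0=0$. For $0<p<1$, define independent random vectors $Y,D,T$ as follows:

- $Y$ is uniform on $G^n$.
- $D$ is uniform on $A^n$.
- $T$ has i.i.d. entries, equal to $0$ with probability $1-p$ and to each of $1,\dots,\kappa$ with probability $p/\kappa$.

The *sample* is $Z=(T_i,\ell_{T_i}(Y_i))_{i\le n}$.

Let $V\le G^n$ be a subgroup with quotient map $\pi$. Let $U$ be a finite random variable such that $(U,Y)$ is independent of $T$. The *defect* of $(V,U)$ is
$$\varepsilon=\frac1n\max\Big\{H(D\mid\pi D),\ \ \log[G^n:V]-H(\pi D),\ \ I(U;Y\mid\pi Y)\Big\}.$$
The first two terms vanish when $A^n$ is a set of coset representatives for $V$. The third measures what $U$ reveals about $Y$ beyond its coset.

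**Proposition 4.** From $\mathcal M$ one can compute $G$, a generating set $A\ni0$ of $G$, forms $\ell_1,\dots,\ell_\kappa$, and rationals $\Lambda>\gamma>0$ such that the following hold for all small $p$.

- **(a)** If $\mathcal M$ halts, there are $n$ and $V$ such that $\pi:A^n\to G^n/V$ is bijective and $I(\pi Y;Z)\ge(\Lambda+\gamma)p^2n$.
- **(b)** For all $n,V,U$, we have $I(U;Z)\le O(p\varepsilon+p^2)\,n$.
- **(c)** If $\mathcal M$ does not halt and $\varepsilon\le p^{3/2}$, then $I(U;Z)\le(\Lambda-\gamma)p^2n$.

Sections 3 and 4 deduce the theorems from this proposition. Sections 5–7 prove it.

## 3. Proof of Theorem 1

### 3.1 Almost translation-invariant encoders

**Lemma 5.** Let $X$ be uniform on $G^n$, let $M=e(X)$, and put $\omega(t)=H(e(X+t)\mid e(X))$. Let $D^*$ be an independent copy of $D$. If $\mathbb E\,\omega(D^*-D)\le\delta n$, then there is a subgroup $V\le G^n$ with
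$$H(M\mid\pi X)+H(\pi X\mid M)=O(\delta n).$$

*Proof.* Since $X$ is uniform, $\omega(t+t')\le\omega(t)+\omega(t')$. Inserting a third, independent copy of $D$ shows that $\mathbb E\,\omega(D'-D'')\le2\delta n$ for *every* coupling of two variables $D',D''$ that are uniform on $A^n$.

We claim that a uniform element of $G$ can be written as a sum of $|G||A|$ differences of variables, each uniform on $A$. Since $A$ contains $0$ and generates $G$, every $g\in G$ has a representation $g=a_1+\dots+a_{|G|}$ with $a_j\in A$. Fix one for each $g$, and take $g$ uniform.

According to a fair coin, use either all the pairs $(a_j,0)$ or all the pairs $(0,a_j)$. Their differences sum to $\pm g$, which is uniform. The two entries of the $j$th pair have the same law $\nu_j$. Write the uniform law on $A$ as $|A|^{-1}\nu_j+(1-|A|^{-1})\nu_j'$, where $\nu'_j$ is a probability law. Put the $j$th pair in a uniformly random one of $|A|$ slots, and fill the other slots with pairs $(b,b)$, where $b\sim\nu'_j$. Every slot now has uniform marginals, which proves the claim.

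Apply the claim independently in each coordinate. It gives $\mathbb E\,\omega(\Theta)=O(\delta n)$ for $\Theta$ uniform on $G^n$.

Let $\tilde X$ be an independent copy of $X$. Put $\tilde M=e(\tilde X)$ and $\Theta=\tilde X-X$, and let $X_\mu$ denote $X$ conditioned on $M=\mu$. Since $\Theta$ is uniform and independent of $X$, averaging over independent values $\mu,\tilde\mu$ of $M$ gives
$$\begin{aligned}
\mathbb E\,\mathrm d[X_\mu;X_{\tilde\mu}]&=H(\Theta\mid M,\tilde M)-H(X\mid M)\\
&=H(\Theta)+H(M)+\mathbb E\,\omega(\Theta)-2H(M)-H(X\mid M)=\mathbb E\,\omega(\Theta).
\end{aligned}$$
Choose $\mu_0$ with $\mathbb E_\mu\mathrm d[X_\mu;X_{\mu_0}]=O(\delta n)$. Apply Theorem B to $X_{\mu_0}$ and the closest $X_\mu$. This gives $V$ with $\mathrm d[X_{\mu_0};U_V]=O(\delta n)$, so $\mathbb E_\mu\mathrm d[X_\mu;U_V]=O(\delta n)$ by the triangle inequality. By (1), twice this last average equals $H(\pi X\mid M)+H(M\mid\pi X)$. ∎

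### 3.2 The source and the converse

User 1 observes $X=D-Y$, which is uniform and independent of $(D,T)$. User 2 observes $(Y,T)$. The function is
$$f(x,(y,t))=(x+y,\ t,\ \ell_t(y)).$$
It is the sum of $(x,0,0)$ and $(y,t,\ell_t(y))$ in $G\times\mathbb Z/(\kappa+1)\times\mathbb F_2$. The decoder wants $F^n=(D,Z)$, and $D$ is independent of $Z$. Put
$$R_0=2\log|A|+H(Z_1).$$

**Lemma 6.** Suppose $\mathcal M$ does not halt and $p$ is small. For any encoders, put $\varphi=H(F^n\mid M_1,M_2)/n$. Then
$$\tfrac1nH(M_1,M_2)\ge R_0-(\Lambda-\gamma)p^2-(2+R_0p^{-3})\varphi. \tag{2}$$

*Proof.* We may assume $\varphi\le p^3$ and $H(M_1,M_2)\le nR_0$, since otherwise (2) is immediate. Define $\alpha,\beta$ by
$$\alpha n=H(M_1)-n\log|A|+\varphi n,\qquad \beta n=H(M_2\mid M_1,D,Z).$$
Since $D$ is independent of $M_2$,
$$H(M_1)\ge H(M_1,D\mid M_2)-\varphi n=n\log|A|+H(M_1\mid M_2,D)-\varphi n.$$
Hence
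$$0\le H(M_1\mid M_2,D)\le\alpha n. \tag{3}$$

Let $D^*$ be a copy of $D$, independent of everything else. Put
$$M^*=e_1(D^*-Y),\qquad U=(M_1,M^*,D,D^*),\qquad \iota=I(U;Z)/n.$$
The variable $D$ is independent of $M_1$ and also of $Z$. Therefore $I(M_1;D,Z)=I(M_1,D;Z)\le\iota n$, and
$$\begin{aligned}
H(M_1,M_2)&=H(D,Z)+H(M_1\mid D,Z)+\beta n-\varphi n\\
&\ge n(R_0+\alpha+\beta-\iota-2\varphi).
\end{aligned}\tag{4}$$
In particular, $\alpha+\beta\le\iota+2\varphi$.

The triple $(M^*,M_2,D^*)$ has the same law as $(M_1,M_2,D)$. So (3) gives
$$H(M^*\mid M_1,D,D^*,Z)\le H(M_2\mid M_1,D,Z)+H(M^*\mid M_2,D^*)\le(\alpha+\beta)n.$$
Removing $Z$ from the conditioning costs at most $\iota n$. With $\omega$ defined from the encoder $e_1$, we obtain
$$\mathbb E\,\omega(D^*-D)=H(M^*\mid M_1,D,D^*)\le2(\iota+\varphi)n.$$
Lemma 5 now gives a subgroup $V$ with $H(M_1\mid\pi X)+H(\pi X\mid M_1)=O(\iota+\varphi)n$. Consequently,
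$$\begin{aligned}
H(D\mid\pi D)&=H(D\mid\pi X,Y,T)\le\varphi n+H(M_1\mid\pi X),\\
\log[G^n:V]&=H(\pi X)\le n\log|A|+\alpha n+H(\pi X\mid M_1),\\
I(U;Y\mid\pi Y)&\le H(M_1,M^*\mid\pi Y,D,D^*)\le2H(M_1\mid\pi X).
\end{aligned}$$
Since $H(\pi D)=n\log|A|-H(D\mid \pi D)$, the defect of $(V,U)$ satisfies $\varepsilon=O(\iota+\varphi)$.

Proposition 4(b) then gives $\varepsilon=O(p\varepsilon+p^2)$. For small $p$ this implies $\varepsilon=O(p^2)$, and hence $\varepsilon\le p^{3/2}$. Proposition 4(c) gives $\iota\le(\Lambda-\gamma)p^2$, and (4) gives (2). ∎

### 3.3 Full support and achievability

Fix a small rational $p$. Replace the first source by $X+E$, where $E$ is independent of everything else and has i.i.d. entries. Each entry is $0$ with probability $1-\nu$ and uniform on $G$ with probability $\nu$. Here $\nu\in(0,1/4)$ is a rational chosen below. The source distribution is now strictly positive, and the decoder wants $(D+E,Z)$.

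**Non-halting case.** Conditioned on a value of $E$, a code for the new source is a code for the old one. Inequality (2) is linear in the two entropies it involves, and conditioning on $E$ decreases both. So (2) also holds for the new source. By Fano's inequality, we can compute $\varepsilon_0>0$ such that symbol error probability at most $\varepsilon_0$ implies
$$\tfrac1nH(M_1,M_2)\ge R_0-(\Lambda-\gamma/2)p^2. \tag{5}$$

**Halting case.** Take $n$ and $V$ from Proposition 4(a). Split a long block of length $n'$ into blocks of length $n$, and send any leftover symbols uncoded.

As in [2], the users send $\pi(X+E)$ and $\pi Y$ for each block, at total rate $2\log|A|$. User 2 also sends $Z$, compressed conditionally on $\pi Y$. This takes asymptotic rate at most $H(Z_1)-(\Lambda+\gamma)p^2$.

The decoder now knows $\pi(D+E)$ in each block, so each guess for $E$ determines $D+E$. With probability tending to 1, $E$ has at most $2\nu n'$ nonzero entries. This leaves at most $2^{\zeta n'}$ candidates for $D+E$, where $\zeta=h_2(2\nu)+2\nu\log|G|$ and $h_2$ is the binary entropy function.

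Both users also send the images of their $G$-valued sequences under one uniformly random homomorphism $G^{n'}\to(\mathbb Z/2^k)^{\lceil2\zeta n'\rceil}$. The decoder adds these images. A wrong candidate matches the sum with probability at most $2^{-2\zeta n'}$, so some fixed choice of homomorphisms has vanishing error. The extra sum rate is $4k\zeta$, and we choose $\nu$ to make it at most $\gamma p^2/2$. Thus
$$R^*\le R_0-(\Lambda+\gamma/2)p^2. \tag{6}$$

Finally, group $t\ge4/(\gamma p^2)$ source symbols into one symbol. This multiplies the bounds (5) and (6) by $t$. Any rational $R$ within distance 1 of $t(R_0-\Lambda p^2)$ satisfies Theorem 1. ∎

## 4. Proof of Theorem 2

The channel inputs are $X_1\in G$, $X_2\in G$ and $(X_3,b)\in G\times\mathbb F_2$. The outputs are
$$Y_1=X_1+D_1,\qquad Y_2=X_2+D_2,\qquad Y_3=\big(X_3+X_1-X_2,\ T,\ b+\ell_T(X_1)\big).$$
Here $D_1,D_2$ are uniform on $A$, $T$ is as before, and these three noises are independent. From now on the same letters denote blocks of length $n$.

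By the standard multi-letter formula [19], the sum capacity is the supremum of $(I_1+I_2+I_3)/n$ over all $n$ and all independent block inputs. Here $I_l$ is the mutual information between input $l$ and output $l$.

Put $S=X_1-X_2$ and $c=\log(|G|/|A|)$. Let $\Theta$ be an independent uniform element of $G^n$. Put $Y=X_1+\Theta$ and $U=(\Theta,S)$, and form the sample $Z$ from $Y$ and $T$. By linearity of the forms,
$$H\big((\ell_{T_i}(X_{1,i}))_i\mid S,T\big)=H(Z\mid U,T)=pn-I(U;Z).$$
Hence $I_3\le n(\log|G|+1-p)-H(S)+I(U;Z)$, with equality when the third input is uniform. With $C_1=c+\log|G|+1-p$, this gives
$$I_1+I_2+I_3\le nC_1-\sigma n+I(U;Z), \tag{7}$$
where
$$\sigma n:=cn+H(S)-I_1-I_2=\mathrm d[X_1;X_2]+\frac12\sum_{l=1}^2H(X_l\mid Y_l)+\frac12\sum_{l=1}^2(cn-I_l). \tag{8}$$
Every term on the right is nonnegative, since $cn-I_l=n\log|G|-H(Y_l)$.

**Halting case.** Take $X_1,X_2$ uniform on the subgroup of Proposition 4(a). Then $\sigma=0$, and $U$ determines $\pi Y$. So the sum capacity is at least $C_1+(\Lambda+\gamma)p^2$.

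**Non-halting case.** It suffices to consider inputs with $I_1+I_2+I_3\ge nC_1$. For these, $\sigma n\le I(U;Z)$.

By (8), $|H(X_l)-cn|=O(\sigma n)$ for $l=1,2$. Theorem B and (1) give a subgroup $V$ with $H(\pi X_1)=O(\sigma n)$ and $|\log|V|-cn|=O(\sigma n)$.

The entropy of $Y_1$ is within $2\sigma n$ of its maximum, so the same holds for $\pi Y_1$. Therefore
$$H(\pi D_1)\ge H(\pi Y_1)-H(\pi X_1)\ge\log[G^n:V]-O(\sigma n)\ge n\log|A|-O(\sigma n).$$
This bounds the first two terms of the defect. For the third, note that
$$H(X_1\mid S)=\tfrac12H(X_1)+\tfrac12H(X_2)-\mathrm d[X_1;X_2]\ge cn-O(\sigma n).$$
It follows that
$$I(U;Y\mid\pi Y)=\log|V|-H(X_1\mid\pi X_1,S)=O(\sigma n).$$

Thus $\varepsilon=O(\sigma)$, and Proposition 4(b) gives $\varepsilon=O(p\varepsilon+p^2)$. For small $p$, Proposition 4(c) applies, and (7) bounds the sum capacity by $C_1+(\Lambda-\gamma)p^2$.

Fix a small rational $p$ and group channel uses as in Section 3.3. This proves Theorem 2. ∎

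## 5. From subgroup tests to linear forms

We now begin the proof of Proposition 4. Let $K,\mathcal P,\lambda$ be given by Theorem A. Encoding group relations by triangles is in the spirit of the Dowling geometries used in [13, 14].

### 5.1 Words and triples

Add free generators $c_w$ for $w\in K$ and $b_Q$ for $Q\in\mathcal P$. Let $\mathcal R$ consist of $K$ and these new generators. The *conflict pairs* are
$$(w,c_w),\qquad(b_Q,b_{Q'})\ \ (Q\ne Q'),\qquad(b_Q,w)\ \ (w\in K\setminus Q),\qquad(b_Q,c_w)\ \ (w\in Q).$$

They have the following property.

> **(∗)** Suppose a point is not fixed by both members of any conflict pair. Then at most $|K|+1$ words of $\mathcal R$ fix it, and equality implies that its pattern lies in $\mathcal P$.

Indeed, equality requires that exactly one word from each pair $w,c_w$ fixes the point, and that one $b_Q$ fixes it. The conflicts involving $b_Q$ then force the pattern to be $Q$.

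Let $\Sigma$ be the set of generators introduced so far. Let $\Omega$ be a finite prefix-closed set of reduced words containing $1$, $\mathcal R$ and $\Sigma^{\pm1}$. Add two further free generators $y,z$. The *triples* are:

- $(yw,\ z,\ ywz)$ for $w\in\Omega$;
- $(ywz,\ z^{-1}s,\ yws)$ for $s\in\Sigma^{\pm1}$ and $w,ws\in\Omega$;
- $(yu,\ u^{-1}v,\ yv)$ for each conflict pair $(u,v)$.

In each triple the three entries are distinct group elements, and the third is the product of the first two. Let $\Gamma$ be the set of all entries.

**Lemma 7.** If $\mathcal M$ halts, there is a finite action in which no element of $\Gamma$ has a fixed point and every point is fixed by exactly $|K|+1$ words of $\mathcal R$.

*Proof.* Take the action from Theorem A, on a set $I$. Number the generators $c_w,b_Q$ from $1$ to $J-1$. We define an action on $I\times\mathbb Z/J\times\mathbb Z/3$.

The original generators act on the first coordinate. The generator $c_w$ fixes the points whose first coordinate is moved by $w$. The generator $b_Q$ fixes the points whose first coordinate has pattern $Q$. At all other points, each of these new generators adds its number to the second coordinate. Both $y$ and $z$ add 1 to the third coordinate.

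Exactly $|K|+1$ words of $\mathcal R$ fix each point. The members of a conflict pair $(u,v)$ could send a point to the same place only by both fixing it, which never happens. So $u^{-1}v$ has no fixed point. Every other element of $\Gamma$ changes the third coordinate. ∎

### 5.2 Colors, ports and forms

We introduce *colors*. Each color has two or three coordinate variables, called *ports*, joined by labeled *arrows*.

- Each $u\in\Gamma$ is a color with ports $0,1$ and one arrow $e_u:0\to1$, labeled $u$.
- Each triple $(u,v,uv)$ is a color with ports $0,1,2$. Its arrows $0\to1$, $1\to2$ and $0\to2$ are labeled $v$, $u$ and $uv$, respectively.

Let $d$ be the number of colors. Write $x_{a,j}$ for port $j$ of color $a$. Each color $a$ also has two *dummy* coordinates $x'_a,x''_a$, which are used only in Section 6. Let $m$ be the total number of coordinates.

Write $e^-$ and $e^+$ for the tail and head ports of an arrow $e$, viewed as linear forms on $\mathbb F_2^m$. The *tied pairs* of forms are:

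1. $(e^-,e^+)$ for every arrow $e$;
2. $(e^-+e_u^-,\ e^++e_u^+)$ for every arrow $e$ of a triple, where $u$ is the label of $e$;
3. $(e_{yw}^-+e_y^-,\ e_{yw}^++e_y^+)$ for every $w\in\mathcal R$.

Pairs of types 1 and 2 are *heavy*, and pairs of type 3 are *light*. The *color set* of a form is the set of colors of its ports. Two distinct forms above have the same color set exactly when they form a tied pair.

The list $\ell_1,\dots,\ell_\kappa$ contains $W$ copies of each form in a heavy pair and one copy of each form in a light pair. The integer $W$ is chosen below. Order the list so that, in every tied pair, the copies of the first form precede those of the second. Put
$$\tau=W^2\cdot\#\{\text{heavy pairs}\}+|K|+1.$$

A *configuration* assigns to each index $i\in[n]$ a linear map $\ell\mapsto\ell[i]$ from forms to a common $\mathbb F_2$-vector space. It is *$\delta$-independent* if, for any two listed forms $\ell,\ell'$ with different color sets, the $2n$ vectors $\ell[i],\ell'[i]$ have nullity at most $\delta n$. In particular, each single family $(\ell[i])_i$ then has nullity at most $\delta n$. Define
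$$\chi(\ell,\ell')=\tfrac1n\#\{i:\ \ell[i]=\ell'[j]\text{ for some }j\ne i\},\qquad \operatorname{score}=\sum_{a<s}\chi(\ell_a,\ell_s).$$

**Lemma 8.** One can compute $W$ and a rational $\delta_1>0$ such that, if $\mathcal M$ does not halt, every $\delta_1$-independent configuration has score at most $\tau-\lambda/2$.

*Proof.* In this proof the implied constants are also independent of $W$. Consider a $\delta$-independent configuration.

Call $i$ *exceptional* if one of its vectors occurs in a dependency of at most four terms, within one of the $2n$-vector families above. In each family, these dependencies span a space of dimension at most $\delta n$. Choosing a basis among them shows that they involve at most $4\delta n$ vectors in total. So there are $O(\delta n)$ exceptional indices.

If $\ell,\ell'$ are equal or have different color sets, only exceptional indices contribute to $\chi(\ell,\ell')$. Therefore
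$$\operatorname{score}\le W^2\sum_{\text{heavy}}\chi+\sum_{\text{light}}\chi+O(\kappa^2\delta). \tag{9}$$
We will choose $\delta$ so that the error term is at most 1. We may also assume that the score is at least $\tau-1$. Then every heavy pair has $\chi\ge1-\eta$, where $\eta=(|\mathcal R|+1)/W^2$.

Below, "almost all" means all but $O(\eta+\delta)n$ indices, and $\approx$ means equality at almost all indices.

*Extracting permutations.* Fix an arrow $e$. For each non-exceptional $i$ for which it is possible, choose $g_e(i)\ne i$ with $e^-[i]=e^+[g_e(i)]$. This partial map is injective, because the vectors $e^-[i]$ at non-exceptional indices are distinct. Extend it to a permutation of $[n]$. For almost all $i$ and every arrow $e$,
$$e^-[i]=e^+[g_e(i)],\qquad g_e(i)\ne i,\qquad g_e(i)\text{ is not exceptional}. \tag{10}$$

Within a triple color, the vectors of port 2 at $g_{1\to2}g_{0\to1}(i)$ and at $g_{0\to2}(i)$ agree for almost all $i$. Hence $g_{1\to2}g_{0\to1}\approx g_{0\to2}$.

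Now consider a pair of type 2 or 3, built from arrows $e,\tilde e$. Suppose $i$ satisfies (10) and contributes to $\chi$, with partner $j$. Then
$$e^+[g_e(i)]+e^+[j]+\tilde e^+[g_{\tilde e}(i)]+\tilde e^+[j]=0.$$
The indices $g_e(i)$ and $g_{\tilde e}(i)$ are not exceptional, so $g_e(i)=j=g_{\tilde e}(i)$. Thus, for this pair,
$$\chi\le\tfrac1n\#\{i:g_e(i)=g_{\tilde e}(i)\}+O(\eta+\delta). \tag{11}$$
Write $g_u=g_{e_u}$. Applying (11) to the pairs of type 2 gives $g_ug_v\approx g_{uv}$ for every triple $(u,v,uv)$.

*Extracting an action.* Define an action $\rho$ of the free group by $\rho(y)=g_y$, $\rho(z)=g_z$ and $\rho(s)=g_y^{-1}g_{ys}$ for $s\in\Sigma$. Call $u\in\Gamma$ *correct* if $g_u\approx\rho(u)$. If two entries of a triple are correct, so is the third.

The elements $y,z,ys$ are correct, and hence so are $yz$ and $ysz$. The triples $(yz,z^{-1}s,ys)$ and $(ysz,z^{-1}s^{-1},y)$ show that $z^{-1}s^{\pm1}$ is correct. Induction on the length of $w$ handles all $yw$ and $ywz$. The remaining triples handle the elements $u^{-1}v$. So every element of $\Gamma$ is correct.

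By (10), $\rho(u^{-1}v)$ moves almost all points for each conflict pair $(u,v)$. So (∗) applies at almost all points. Combining (11), (∗) and Theorem A gives
$$\sum_{\text{light}}\chi\le\frac1n\sum_{w\in\mathcal R}|\operatorname{Fix}\rho(w)|+O(\eta+\delta)\le|K|+1-\lambda+O(\eta+\delta).$$
By (9), the score is at most $\tau-\lambda+O(\eta)+O(\kappa^2\delta)$. Choose $W$ large, and then choose $\delta_1$ small. ∎

## 6. The set $A$

Every subgroup $V\le G^n$ has an associated configuration. Let $V_0\subseteq(\mathbb F_2^m)^n$ be the reduction of $V$ modulo 2, and let $\ell[i]\in V_0^*$ be the functional $x\mapsto\ell(x_i)$.

We choose $A$ so that small defect forces this configuration to be nearly independent. Each binary digit after the lowest enforces one independence condition.

Enumerate the pairs of listed forms with different color sets as $j=1,\dots,k-1$. This defines $k\ge2$, and hence $G=(\mathbb Z/2^k)^m$.

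For the $j$th pair $\ell,\ell'$, order the colors so that the last color of $\ell$ differs from the last color of $\ell'$. This is possible by putting last a color that occurs in only one of the two forms. Assign $\ell$ and $\ell'$ to their last colors, and assign $x_{a,0}$ to every other color $a$.

These $d$ forms define a map $L_j:\mathbb F_2^m\to\mathbb F_2^d$. It is *triangular*: the form assigned to color $a$ is one port of $a$, possibly plus a port of an earlier color. In particular, $L_j$ is surjective. Put
$$A_0=\{x\in\mathbb F_2^m:\ x_{a,0}=x'_ax''_a\text{ for all colors }a\},\qquad A_j=\ker L_j\quad(1\le j<k).$$
Each of these sets has $2^{m-d}$ elements. Write $x^{(j)}\in\mathbb F_2^m$ for the vector of $j$th binary digits of $x\in G$, and define
$$A=\{x\in G:\ x^{(j)}\in A_j\text{ for }0\le j<k\}.$$

The set $A_0$ contains every unit vector except those of the ports $x_{a,0}$. For each $a$, it also contains the sum of the unit vectors of $x_{a,0},x'_a,x''_a$. So $A_0$ spans $G/2G$, and $A$ generates $G$. Clearly $0\in A$.

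**Lemma 9.** If $\mathcal M$ halts, there are $n$ and $V$ such that $\pi:A^n\to G^n/V$ is bijective and the associated configuration is $0$-independent with score at least $\tau$.

*Proof.* Let $\rho$ be the action of Lemma 7, on $[n]$. Let $V$ consist of the $x\in G^n$ that satisfy two conditions:

- All dummy coordinates vanish.
- For each arrow with label $u$ and each index $i$, the tail port at $i$ equals the head port at $\rho(u)i$.

Since $\rho$ is an action, the ports $x_{a,0}$ can be chosen freely, and the other ports of color $a$ are permuted copies of them. Thus $|V|=2^{kdn}=|G|^n/|A|^n$. The space $V_0$ is defined by the same equations over $\mathbb F_2$.

By triangularity, each $L_j$, applied at all $n$ indices, is a bijection $V_0\to\mathbb F_2^{dn}$. This gives $0$-independence. By Lemma 7, every heavy pair has $\chi=1$, and the light pairs contribute at least $|K|+1$. So the score is at least $\tau$.

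It remains to show that $\pi$ is injective on $A^n$. Suppose distinct $x,\tilde x\in A^n$ have $x-\tilde x\in V$, and let $j$ be the lowest digit at which they differ. Then $v=x^{(j)}+\tilde x^{(j)}$ is a nonzero element of $V_0$.

If $j\ge1$, then $L_jv=0$, which is impossible. If $j=0$, the dummy coordinates of $x^{(0)}$ and $\tilde x^{(0)}$ agree. By the definition of $A_0$, their ports $x_{a,0}$ agree too. Hence $v=0$, again a contradiction. ∎

**Lemma 10.** If $(V,U)$ has defect $\varepsilon$, the configuration associated with $V$ is $(k+2)\varepsilon$-independent.

*Proof.* For $0\le j<k$, put
$$V_j=\{x\bmod2:\ x\in G^n,\ 2^jx\in V\},\qquad d_j=\dim V_j.$$
These spaces increase with $j$. The quotient $(V+2^jG^n)/(V+2^{j+1}G^n)$ is isomorphic to $\mathbb F_2^{mn}/V_j$.

The entropy of $\pi D$ is within $\varepsilon n$ of its maximum. The same therefore holds for its quotient $D\bmod(V+2^{j+1}G^n)$. This quotient is determined by the digits $D^{(0)},\dots,D^{(j-1)}$ together with $D^{(j)}\bmod V_j$. Hence
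$$\sum_{t\le j}(mn-d_t)-\varepsilon n\le j(m-d)n+H(D^{(j)}\bmod V_j). \tag{12}$$
Taking $j=0$ gives $d_0\ge(d-\varepsilon)n$.

Given $\pi D$ and the lower digits, the top digit of $D$ is uniform on a coset of $V_{k-1}\cap A_{k-1}^n$. Since $H(D\mid\pi D)\le\varepsilon n$, this intersection has dimension at most $\varepsilon n$. So $d_{k-1}\le(d+\varepsilon)n$, and every $d_j$ is within $\varepsilon n$ of $dn$.

For $j\ge1$ we have $H(D^{(j)}\bmod V_j)=\dim(A_j^n+V_j)-d_j$. Thus (12) gives
$$\operatorname{codim}(A_j^n+V_j)\le\varepsilon n+\sum_{t<j}(d_t-dn)\le k\varepsilon n.$$
Replacing $V_j$ by $V_0$ increases this codimension by at most $2\varepsilon n$. Finally, $\operatorname{codim}(A_j^n+V_0)$ is the nullity of the $dn$ functionals on $V_0$ given by $L_j$. These include the $2n$ functionals of the $j$th pair of forms. ∎

## 7. The information in a sparse sample

Put $\xi=Y\bmod2$, $\bar\xi=\xi\bmod V_0$ and $v_{s,i}=\ell_s[i]\in V_0^*$. Given $\bar\xi$, the entropy of any set of bits $\ell_s(\xi_i)$ equals the rank of the corresponding vectors $v_{s,i}$.

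For a subspace $N\subseteq V_0^*$, let $\chi_N$ and $\operatorname{score}_N$ refer to the configuration taken modulo $N$. Both are nondecreasing in $N$.

The next lemma shows that, to order $p^2$, the information in the sample comes from pairwise coincidences. Its bounds are uniform in $n$.

**Lemma 11.** Suppose each family $(v_{s,i})_{i\le n}$ has nullity at most $\delta n$, and $I(U;\xi\mid\bar\xi)\le\delta n$. Then
$$I(U;Z)\le\kappa(2p\delta+p^2)n. \tag{13}$$
Further, let $0<r\le1/2$ and $u_0=r^2\exp(-r^{-3})$. If $p,\delta\le u_0$, there is a subspace $N$ with $\dim N\le\kappa\sqrt r\,n$ such that
$$\frac{I(U;Z)}n\le2\kappa p\delta+p^2\left(\frac{\operatorname{score}_N}{\kappa^2}+23\kappa\sqrt r+\frac{\kappa\delta}{ru_0}\right). \tag{14}$$

*Proof.* **Step 1: raising the sampling rates.** Give each index $i$ an independent uniform *type* $\theta_i\in[\kappa]$ and an independent uniform mark in $[0,1]$. All information quantities in Steps 1 and 2 are conditioned on the types and marks. Given these, the bits $\ell_{\theta_i}(\xi_i)$ are independent and uniform.

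Let $B_s(t)$ be the collection of bits with type $s$ and mark at most $t$. Define $B_{<s}(t)$ in the same way for types less than $s$.

We use a standard inequality of Shearer type. Suppose $b_1,b_2,\dots$ are independent, $Q$ is any random variable, and $J$ is an independent random set containing each index with probability $t$. Then
$$I(b_J;Q\mid J)\le t\,I(b;Q). \tag{15}$$
Indeed, independence of the $b_i$ gives $I(b_i;Q\mid b_{J\cap[i-1]})\le I(b_i;Q\mid b_{[i-1]})$ for each fixed $J$. Sum over $i\in J$ and average.

By the chain rule,
$$I(U;Z)=\sum_sI\big(B_s(p);U,B_{<s}(p)\big).$$
For $p\le u,r\le1$, three applications of (15) give
$$\begin{aligned}
I\big(B_s(p);U,B_{<s}(p)\big)&\le\frac pr\,I\big(B_s(r);U,B_{<s}(p)\big)\\
&\le\frac pr\,I(B_s(r);U)+\frac pr\,I\big(B_{<s}(p);U,B_s(r)\big)\\
&\le p\,I(B_s(1);U)+\frac{p^2}{ru}\,I\big(B_{<s}(u);U,B_s(r)\big).
\end{aligned}\tag{16}$$
Also, $I(B_s(1);U)\le I(B_s(1);\bar\xi)+\delta n\le2\delta n$. Taking $u=r=1$ proves (13).

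**Step 2: passing to linear algebra.** From now on, $r$ is as in the second part of the lemma. Fix $s$. Take $u_0\le u\le r^2$ and $0\le t\le r$.

Sample the vectors corresponding to $B_{<s}(u)$ and $B_s(t)$. Each index $i$ independently does exactly one of the following:

- It contributes $v_{a,i}$, with probability $u/\kappa$ for each $a<s$.
- It contributes $v_{s,i}$, with probability $t/\kappa$.
- It is *idle*, with the remaining probability $q\ge1-r$.

Let $N$ be the span of the sampled vectors. Let $N_i$ and $N_{ij}$ be the spans obtained by omitting the contributions of the indicated indices. Define
$$g(u,t)=\frac1\kappa\sum_{a<s}\sum_i\Pr(v_{a,i}\in N_i),\qquad h(u,t)=\frac1\kappa\sum_i\Pr(v_{s,i}\in N_i).$$
These are polynomials in $u,t$. They are nondecreasing in both variables and take values in $[0,n]$.

The quantity $I(B_{<s}(u);\bar\xi,B_s(r))$ is the expected nullity of the sampled vectors of types less than $s$, taken modulo the sampled vectors of type $s$. The nullity of a family is at most the number of its members that lie in the span of the others. Hence
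$$I\big(B_{<s}(u);U,B_s(r)\big)\le u\,g(u,r)+\delta n. \tag{17}$$

We also have
$$\kappa\,h(u,t)\le4un,\qquad g(u,0)\le4un. \tag{18}$$
To see the first bound, consider the sampled vectors of type $s$ together with those $v_{s,i}\in N$ for which $i$ is idle. This family lies in $N$ and has nullity at most $\delta n$. So the number of these idle indices is at most $\delta n$ plus the number of sampled vectors of other types. Taking expectations gives $q\kappa h\le(\delta+u)n\le2un$.

For the second bound, take $t=0$. For each $a<s$, at most $\dim N+\delta n$ of the vectors $v_{a,i}$ lie in $N$, and $\mathbb E\dim N\le un$. This gives $q\,g(u,0)\le2un$.

**Step 3: a differential inequality.** For types $a,b\le s$, put
$$Q_{ab}=\mathbb E\,\#\{(i,j):\ i\ne j\text{ are idle and }v_{a,i}\equiv v_{b,j}\not\equiv0\pmod N\}.$$
Over $\mathbb F_2$, adjoining $v_{b,j}$ to $N_{ij}$ newly brings $v_{a,i}$ into the span exactly when $v_{a,i}\equiv v_{b,j}\not\equiv0$ modulo $N_{ij}$. Both indices are idle with probability $q^2$, independently of $N_{ij}$. Differentiating the product measure, as in the Margulis–Russo formula, therefore gives
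$$\partial_tg=\frac{\sum_{a<s}Q_{as}}{(\kappa q)^2},\qquad
\partial_ug=\frac{\sum_{a,b<s}Q_{ab}}{(\kappa q)^2},\qquad
\partial_th=\frac{Q_{ss}}{(\kappa q)^2}. \tag{19}$$

Consider a nonzero coset of $N$. Suppose it contains $v_{a,i}$ for $x$ idle indices $i$, and $v_{s,j}$ for $y$ idle indices $j$. The cosets with $y=1$ together contribute at most $n\chi_N(\ell_a,\ell_s)$ pairs to the count defining $Q_{as}$. For $x\ge1$, $y\ge2$ and any $\mu>0$,
$$xy\le y+\mu(x-1)^2+\frac{y^2}{4\mu}\le\mu\,x(x-1)+(1+\mu^{-1})\,y(y-1).$$
Summing over cosets gives
$$Q_{as}\le n\,\mathbb E\chi_N(\ell_a,\ell_s)+\mu Q_{aa}+(1+\mu^{-1})Q_{ss}.$$

Let $\chi_s^*$ be the maximum of $\sum_{a<s}\chi_{N'}(\ell_a,\ell_s)$ over subspaces $N'$ of dimension at most $\sqrt r\,n$. Since $\mathbb E\dim N\le rn$, Markov's inequality gives
$$\mathbb E\sum_{a<s}\chi_N(\ell_a,\ell_s)\le\chi_s^*+\kappa\sqrt r.$$
Take $\mu=u/r^2$ and use (19). We obtain
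$$\partial_tg\le\frac{n(\chi_s^*+\kappa\sqrt r)}{\kappa^2(1-r)^2}+\frac u{r^2}\,\partial_ug+\kappa\Big(1+\frac{r^2}u\Big)\partial_th.$$

**Step 4: averaging over scales.** Integrate over $0\le t\le r$. By (18) and $u\le r^2$,
$$g(u,r)\le\frac{rn(\chi_s^*+\kappa\sqrt r)}{\kappa^2(1-r)^2}+12r^2n+\frac1{r^2}\int_0^ru\,\partial_ug(u,t)\,dt.$$
Average over $u\in[u_0,r^2]$ with respect to the probability measure $r^3\,du/u$. Since $0\le g\le n$, the last term has average at most $r^2n$. The left side is always at least $g(u_0,r)$. Using $(1-r)^{-2}\le1+6r\le4$ and $\chi_s^*\le\kappa$, we get
$$g(u_0,r)\le rn\big(\chi_s^*/\kappa^2+23\sqrt r\big).$$

Insert this into (17) and (16) with $u=u_0$, and sum over $s$. Finally, take $N$ to be the sum of the $\kappa$ subspaces that attain the maxima $\chi_s^*$. Then $\dim N\le\kappa\sqrt r\,n$ and $\sum_s\chi_s^*\le\operatorname{score}_N$. This proves (14). ∎

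### Proof of Proposition 4

Put
$$\gamma=\frac{\lambda}{8\kappa^2},\qquad\Lambda=\frac{\tau}{\kappa^2}-2\gamma.$$

**(a)** Take $V$ from Lemma 9. Since $\pi Y$ determines $\bar\xi$, the information $I(\pi Y;Z)$ is at least the expected nullity of the sampled family $(v_{T_i,i})_{T_i\ne0}$.

A class of $t\ge1$ equal sampled vectors contributes at least $t-1\ge\binom t2-\binom t3$ to this nullity. The expected number of equal sampled pairs is at least $\tau n(p/\kappa)^2$. By $0$-independence, each vector occurs at most $\kappa$ times among the $v_{s,i}$. So the expected number of equal sampled triples is at most $\kappa^3n(p/\kappa)^3$. For $p\le\gamma$,
$$I(\pi Y;Z)\ge(\tau/\kappa^2-p)p^2n\ge(\Lambda+\gamma)p^2n.$$

**(b)** Since $Y$ is uniform, its quotients $\pi Y$ and $\xi$ are conditionally independent given their common quotient $\bar\xi$. Hence
$$I(U;\xi\mid\bar\xi)\le I(U,\pi Y;\xi\mid\bar\xi)=I(U;\xi\mid\pi Y)\le\varepsilon n.$$
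Together with Lemma 10, this shows that Lemma 11 applies with $\delta=(k+2)\varepsilon$. Inequality (13) gives (b).

**(c)** Choose a rational $r\in(0,1/2]$ with $\kappa\sqrt r\le\delta_1/2$ and $23\kappa\sqrt r\le\gamma/2$. Put $\delta=(k+2)p^{3/2}$. For small $p$,
$$p,\delta\le u_0,\qquad\delta\le\frac{\delta_1}2,\qquad\frac{2\kappa\delta}p+\frac{\kappa\delta}{ru_0}\le\frac\gamma2.$$
Take $N$ from Lemma 11. Passing to the quotient by $N$ increases each nullity by at most $\dim N$, so the quotient configuration is $\delta_1$-independent. Lemma 8 gives
$$\frac{\operatorname{score}_N}{\kappa^2}\le\frac{\tau-\lambda/2}{\kappa^2}=\Lambda-2\gamma.$$
Inequality (14) now gives $I(U;Z)\le(\Lambda-\gamma)p^2n$.

This proves Proposition 4, and with it Theorems 1 and 2. ∎
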